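\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newtheorem*{thmnn}{Theorem}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{The Rigidity of Rational Maps between Locally Symmetric Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section*{Introduction}

The quotient $X=\Gamma\backslash D$ of a bounded symmetric domain by an irreducible arithmetic group is a quasi-projective variety, and in dimension at least 2 it is very rigid. By the theorems of Mostow and Prasad, the abstract group $\Gamma$ determines the locally symmetric metric. When $D$ has rank at least 2 and the groups are torsion-free, the theorems of Margulis and Mok show that holomorphic maps from $X$ to other such quotients are totally geodesic (see \cite{[Ma]} and \cite{[M1]}).

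These results depend on the orbifold structure of $X$ and on the position of its cusps, and the field of modular functions records neither. A rational map may contract divisors, or send them to the cusps or to the branch locus, and it need not induce any homomorphism between the arithmetic groups. The many rational Hilbert, Siegel, and Picard modular varieties show that the field can indeed forget the group completely. Our aim is to prove that, for congruence groups in any fixed dimension, such a loss of information occurs only finitely many times.

The problem of deciding whether the automorphisms of a field of modular functions all come from the domain has been studied for particular families of groups. Freitag \cite{[F]} showed that compactified Hilbert modular varieties of high principal level contain no rational or elliptic curves, and applied this to the automorphisms of their function fields. General hyperbolicity theorems for high level covers of a fixed variety are proved in \cite{[Na]} and \cite{[Br]}. At level one, Freitag, Weissauer, and Tsuyumine used explicit modular forms to study the divisors of $\mathcal{A}_{g}$, with the consequence that $\mathcal{A}_{g}$ has no non-trivial birational automorphisms for $g\geq10$ (see \cite{[W]} and \cite{[T2]}, as well as \cite{[T1]} for Hilbert modular groups). We know of no earlier result that covers all the groups in a given dimension. Such a result must allow reflections, narrow cusps, and rational subvarieties, all of which occur in varieties of arbitrarily large volume.

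\smallskip

For stating the theorems, we call a rational map $\Gamma'\backslash D'\dashrightarrow\Gamma\backslash D$ \emph{modular} if it is induced by a totally geodesic holomorphic map from $D'$ to $D$, possibly a constant one. A modular birational map comes from an isomorphism of the domains that carries $\Gamma'$ onto $\Gamma$. The lattices may have torsion, they may or may not be cocompact, and they are counted up to conjugacy.
\begin{thmnn}
Fix $n\geq2$. Among the $n$-dimensional quotients of bounded symmetric domains by irreducible congruence lattices, only finitely many admit a non-modular birational map to a variety of the same kind. Every other quotient $\Gamma\backslash D$ is determined within this class, together with $D$ and $\Gamma$, by its function field, and its group of birational automorphisms is $N_{\Aut(D)}(\Gamma)/\Gamma$.
\end{thmnn}
This is Theorem \ref{birat}, and it includes ball quotients. When the source has higher rank we prove a birational form of superrigidity, with no restriction on the dimension or on the volume of the source.
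\begin{thmnn}
Let $D$ be a bounded symmetric domain of dimension at least 2. For all but finitely many irreducible congruence lattices $\Gamma\subseteq\Aut(D)$ there is a hypersurface $Z\subseteq\Gamma\backslash D$ with the following property. If $\Gamma'$ is any irreducible lattice acting on any domain $D'$ of rank at least 2, then every rational map $\Gamma'\backslash D'\dashrightarrow\Gamma\backslash D$ whose image is not contained in $Z$ is modular. When no factor of $D$ is a ball, the congruence condition can be omitted.
\end{thmnn}
See Theorem \ref{super} and Corollary \ref{dominant}. The hypersurface is necessary: every Hilbert modular variety contains an image of the $j$-line, and every rational function on the source defines a map to that curve. The finite sets of exceptions are not determined by our argument.

As an example, consider the moduli space $\mathcal{F}_{2d}$ of quasi-polarized K3 surfaces of degree $2d$. We show in Theorem \ref{K3} that for large $d$ its birational automorphism group is $(\mathbb{Z}/2\mathbb{Z})^{\nu(d)-1}$, where $\nu(d)$ is the number of primes dividing $d$, and that it is dominated by $\mathcal{F}_{2d'}$ exactly when $d'/d$ is the square of an integer.

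\smallskip

The proofs require only one thing from the target, namely a modular form whose vanishing at the cusps and along the branch locus is large compared with its weight. Using such forms to absorb poles is a classical idea (see, e.g., \cite{[T2]} and \cite{[GHS]}). We obtain one for almost every lattice, with no analysis of the singularities, by showing that Jacobians of cusp forms generate a linear system of almost full volume. This rests on Benjamini--Schramm convergence, proved in \cite{[ABB]}, \cite{[Le]}, and \cite{[FHR]}, and on a convergence of Bergman kernels of the type introduced in \cite{[K]}.

With a rational map we then associate a tensor on the source, whose poles are controlled by this form. In higher rank the tensor is a Wronskian. It vanishes by an ergodic argument modeled on \cite{[M1]} and \cite{[M2]}, and the Ax--Schanuel theorem of \cite{[MPT]} converts this vanishing into modularity. For balls the tensor is the Schwarzian derivative, and we show that it cannot have few poles, by applying the method of Hersch and Li--Yau \cite{[LY]} along complex geodesics.

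\smallskip

There are six sections. Section \ref{Arcs} sets up the notation and defines the required vanishing property, and Section \ref{Steep} constructs forms having it. Section \ref{Discs} contains the two vanishing results for tensors on the source. Section \ref{HighRank} treats sources of higher rank, and Section \ref{Balls} treats ball quotients and deduces the theorem on birational maps. Section \ref{K3Sec} works out the example of K3 surfaces.

\section{Modular Forms along Arcs \label{Arcs}}

We begin by collecting the standard facts about locally symmetric varieties that we use, and by describing the behavior of a modular form along a punctured disc.

\medskip

Let $D\subseteq\mathbb{C}^{n}$, with $n\geq2$, be a bounded symmetric domain in its Harish-Chandra realization. Let $G$ be the identity component of $\Aut(D)$, and let $\mathfrak{g}$ be its Lie algebra. Until Section \ref{K3Sec}, a \emph{lattice} is a lattice $\Gamma\subseteq\Aut(D)$ such that $\Gamma\cap G$ is irreducible and arithmetic. Thus $\Gamma\cap G$ comes from an arithmetic subgroup of a $\mathbb{Q}$-simple adjoint group $\mathbf{G}$, through a surjection $\mathbf{G}(\mathbb{R})^{0}\to G$ with compact kernel. In rank at least 2 arithmeticity follows from irreducibility, by \cite{[Ma]}. A lattice is a \emph{congruence lattice} if it contains the image of a congruence subgroup of the simply connected cover of $\mathbf{G}$. We count the disc as a ball, and objects associated with a second domain $D'$ will carry a prime.

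A \emph{modular form of weight $k$} is a $\Gamma$-invariant holomorphic section of $K_{D}^{k}$. We denote the invariant norm by $\|\cdot\|$, and the Chern form of $K_{D}$ by $\omega$. By \cite{[BB]}, the quotient $X=\Gamma\backslash D$ has a normal projective compactification $X^{*}$, carrying an ample $\mathbb{Q}$-line bundle $\lambda$ such that the modular forms of weight $k$ are the sections of $\lambda^{k}$. The boundary has codimension at least 2, so that meromorphic functions on $X$ are rational. A form of positive weight with bounded norm is a cusp form, that is, it vanishes on $X^{*}\setminus X$.

We shall use the following results of \cite{[Mu]}. If $\Gamma$ is neat, then every homogeneous Hermitian bundle on $X$ has a canonical extension to a smooth toroidal compactification. In a local frame of this extension, the metric and its inverse grow at most polynomially in the logarithms of the boundary coordinates. The extension of $K_{D}$ is the pull-back of $\lambda$, the form $\omega$ has Poincar\'{e} growth, and for every divisor $E$ on $X$ we have
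\[\vol(X):=\int_{X}\omega^{n}=\lambda^{n}\qquad\mathrm{and}\qquad\deg E:=\int_{E}\omega^{n-1}=E\cdot\lambda^{n-1}.\]
The first formula holds for every lattice, by passing to a neat subgroup.

Finally, set $V:=\bigwedge^{n}\mathfrak{g}_{\mathbb{C}}$. The cotangent space at a point of the compact dual $\check{D}$ is the nilradical of the Lie algebra of its stabilizer. Taking the top exterior power gives an $\Aut(D)$-equivariant embedding of $\check{D}$ into the space $\mathbb{P}(V)$ of lines in $V$, under which the tautological line bundle restricts to $K_{D}$.

\smallskip

Let $\mathcal{H}$ be the upper half-plane, with coordinate $\tau$, and set $t:=e^{2\pi i\tau}$. An \emph{arc} consists of a holomorphic map $c:\mathcal{H}\to D$ and an element $g\in\Gamma$ such that $c(\tau+1)=gc(\tau)$. We call it \emph{ramified} if $g\neq1$. An arc induces a map from the punctured $t$-disc to $X$, which extends to a map from the full disc to $X^{*}$ by \cite{[Bo]}. For a modular form $F$ we let $\ord_{c}F\in\mathbb{Q}_{\geq0}\cup\{\infty\}$ be the order at $t=0$ of the pull-back of $F$. This is computed by raising $F$ to a power that is a section of a line bundle on $X^{*}$, and dividing by the exponent.

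\begin{lem}
Let $c_{y}$ be a family of arcs with the same element $g$, depending holomorphically on a point $y$ of a polydisc. Then $g^{e}=\exp(eN)$ for some integer $e\geq1$ and some nilpotent $N\in\mathfrak{g}$. Given any such $e$, set $u:=e^{2\pi i\tau/e}$. Near $(u,y)=(0,0)$ there is a nowhere vanishing holomorphic function $\psi(u,y)$, with values in $V$, such that
\[\sigma:=\exp(\tau N)\psi(u,y)\quad\mathrm{spans\ the\ line}\quad c_{y}(\tau)\in\mathbb{P}(V).\]
If $F$ has weight $k$ then $F\big(c_{y}(\tau)\big)=h(u,y)\sigma^{k}$ with $h$ holomorphic, and the order of $h(\cdot,y)$ at $u=0$ is $e\cdot\ord_{c_{y}}F$. \label{local}
\end{lem}

\begin{proof}
Up to replacing $g$ by a power, the family defines a polarized integral variation of Hodge structure on the Lie algebra of $\mathbf{G}$. The first two assertions are therefore Borel's monodromy lemma and the nilpotent orbit theorem (see Section 4 of \cite{[Sc]}). Since $\sigma(\tau+e)=g^{e}\sigma(\tau)$, the function $h$ is single-valued and holomorphic for $u\neq0$. Now fix $y$. The norm of $\sigma$ lies between two powers of $\big|\log|t|\big|$, by Section 6 of \cite{[Sc]}. The same holds for the norm of a local generator of a power of $\lambda$, by \cite{[Mu]}. Comparing the two resulting expressions for $\|F\|$ shows that $\log|h|/\log|t|$ tends to $\ord_{c_{y}}F\geq0$, and the lemma follows.
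\end{proof}

The operator $t\partial_{t}$ acts as $\frac{u}{e}\partial_{u}$ and takes $\tau$ to a constant. Hence if $\partial_{1},\ldots,\partial_{j}$ are holomorphic vector fields in the variables $(t,y)$, then
\begin{equation}
\partial_{1}\cdots\partial_{j}\sigma=t^{-j}\exp(\tau N)\psi_{j}(u,y)\quad\mathrm{with\ }\psi_{j}\mathrm{\ holomorphic}. \label{deriv}
\end{equation}

\begin{defn}
Given $A>0$, a non-zero modular form $F$ of weight $k>0$ is called \emph{$A$-steep} if $\ord_{c}F\geq Ak$ for every ramified arc $c$. \label{steepdef}
\end{defn}
Powers of an $A$-steep form $F$ are also $A$-steep. Constant arcs show that $F$ vanishes at every point with a non-trivial stabilizer, so that $D\to X$ is a covering map over the set where $F\neq0$.

Let $f$ be a rational map from a smooth variety $X'$ to $X$, with $F\circ f\not\equiv0$. On a suitable Zariski open subset $U\subseteq X'$, with universal cover $\tilde{U}$, the map $f$ then lifts to a holomorphic map $\tilde{f}:\tilde{U}\to D$ that is equivariant with respect to a homomorphism $\pi_{1}(U)\to\Gamma$. For every equivariant map of this kind, Lemma \ref{local} applies at a general point of each prime divisor $E=\{t=0\}$ of $X'$, with $g$ the local monodromy. We say that $E$ is \emph{ramified} if $g\neq1$. Otherwise we take $e=1$ and $N=0$, and then $\sigma$ is holomorphic across $E$.

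\section{The Existence of Steep Forms \label{Steep}}

We show here that almost every lattice admits an $A$-steep form. Jacobians of cusp forms have a fixed weight, and vanish to a fixed positive order along all the ramified arcs. When they are numerous enough, an inequality between intersection numbers allows us to keep this vanishing while giving up most of the weight.

\medskip

Given modular forms $F_{0},\ldots,F_{n}$ of weight 2, viewed as functions of the coordinates $z_{1},\ldots,z_{n}$, let $J$ be the determinant with columns $(F_{j},\partial_{1}F_{j},\ldots,\partial_{n}F_{j})$. It represents $F_{0}^{n+1}d(F_{1}/F_{0})\wedge\ldots\wedge d(F_{n}/F_{0})$, and is therefore a modular form of weight $2n+3$.

\begin{lem}
There is a constant $\kappa>0$, depending only on $D$, such that if the forms $F_{j}$ have bounded norm then $\ord_{c}J\geq\kappa$ for every ramified arc $c$. \label{Jacord}
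\end{lem}

\begin{proof}
Assume first that the element $g$ of the arc has infinite order. As stabilizers of points of $D$ are finite, the arc must tend to a point of $X^{*}\setminus X$. In particular $X$ is not compact, so that $\mathbf{G}(\mathbb{R})$ has no compact factors and $\Gamma\cap G$ preserves a $\mathbb{Z}$-structure on $\mathfrak{g}$. The number $e$ from Lemma \ref{local} can thus be bounded in terms of $D$. By Cauchy's estimates and homogeneity $J$ has bounded norm, hence it is a cusp form. Therefore $\ord_{c}J$ is positive, and by Lemma \ref{local} it is at least $\frac{1}{e}$.

Assume now that $g$ has finite order. Then $c$ is a bounded function of $u$, and by the maximum principle its value at $u=0$ lies in $D$. After conjugating we may assume that this value is 0. Then $g$ fixes 0 and is linear, and we choose linear coordinates in which it is diagonal, with eigenvalues $e^{2\pi ia_{j}}$ for $0\leq a_{j}<1$. The function $z_{j}\circ c$ has order at least $a_{j}$ in $t$. We give $z_{j}$ the degree $a_{j}$, and it suffices to show that every monomial in the Taylor series of $J$ has degree at least $\frac{1}{2}$.

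Invariance under $g$ implies that the degrees of all the monomials of all the forms $F_{l}$ are congruent modulo $\mathbb{Z}$ to one number $0\leq b<1$. If $b>0$, then $bJ$ is obtained from $J$ by replacing the first row with the functions $bF_{l}-\sum_{j}a_{j}z_{j}\partial_{j}F_{l}$, whose monomials have degree at least $b+1$. If $b=0$, choose $j$ such that $a_{j}$ is the smallest non-zero exponent. Every monomial of $\partial_{j}F_{l}$ has degree at least $1-a_{j}$. This degree is positive, hence it is also at least $a_{j}$, and so at least $\frac{1}{2}$. In both cases one row of the determinant gives the required bound.
\end{proof}

A point $z\in D$ is \emph{$R$-thick} if every non-trivial element of $\Gamma$ moves it by a distance of at least $R$. Let $J_{I}$ run over the Jacobians of the $(n+1)$-element subsets of an orthonormal basis for the space of bounded forms of weight 2.

\begin{lem}
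For every $\eta>0$ there exists $R$, depending only on $D$ and $\eta$, such that at every $R$-thick point the forms $J_{I}$ do not all vanish, and
\[\Big(\tfrac{i}{2\pi}\partial\overline{\partial}\log\sum_{I}|J_{I}|^{2}\Big)^{n}\geq(1-\eta)(2n+3)^{n}\omega^{n}.\] \label{Bergman}
\end{lem}

\begin{proof}
Let $\mathcal{B}(z,w)$ be the Bergman kernel of $D$, so that $\omega=\frac{i}{2\pi}\partial\overline{\partial}\log\mathcal{B}(z,z)$, and set
\[\mathcal{K}(z,w):=\sum_{\gamma\in\Gamma}\mathcal{B}(\gamma z,w)^{2}\det\big(d\gamma(z)\big)^{2}.\]
The invariant norm of $\mathcal{B}(z,w)^{2}$ is symmetric in the two variables, and its integral over either one is a finite constant. The mean value inequality on the unit balls around the orbit of $w$ thus shows that $\mathcal{K}(\cdot,w)$ is a bounded modular form. Moreover, $\mathcal{B}^{2}$ reproduces the bounded holomorphic sections of $K_{D}^{2}$ up to a positive constant, as one sees at $w=0$ from circular symmetry. By unfolding, $\mathcal{K}$ is a positive multiple of the reproducing kernel of the space of bounded forms of weight 2. The Cauchy--Binet formula then shows that $\sum_{I}|J_{I}|^{2}$ is a positive multiple of
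\begin{equation}
\det\big(\partial_{j}\overline{\partial}_{l}\mathcal{K}(z,z)\big)_{0\leq j,l\leq n},\quad\mathrm{where\ }\partial_{0}\mathrm{\ is\ the\ identity}. \label{Gram}
\end{equation}

After conjugating $\Gamma$ we may assume that the thick point is 0. For $z$ and $w$ in a small fixed neighborhood of 0, the unit balls around the points $\gamma z$ with $\gamma\neq1$ are disjoint, and their distance from $w$ is at least $R-2$. Hence $\mathcal{K}-\mathcal{B}^{2}$ is bounded there by the tail of a convergent integral, and tends to 0 as $R\to\infty$, uniformly in $\Gamma$. As this difference is holomorphic in $z$ and $\overline{w}$, its derivatives tend to 0 as well. With $\mathcal{B}^{2}$ in place of $\mathcal{K}$, the determinant from Equation \eqref{Gram} equals $\mathcal{B}^{2n+2}\det(\partial_{j}\overline{\partial}_{l}\log\mathcal{B}^{2})_{1\leq j,l\leq n}$, which by homogeneity is a positive multiple of $\mathcal{B}^{2n+3}$. The form in question therefore tends to $(2n+3)\omega$ at 0, which gives the assertion.
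\end{proof}

We shall need the Diskant inequality, which is Theorem F of \cite{[BFJ]}. Let $M$ and $L$ be nef and big classes on an $n$-dimensional projective manifold, and let $s$ be the largest number for which $M-sL$ is pseudo-effective. Then
\begin{equation}
\Big((M^{n-1}L)^{\frac{1}{n-1}}-s(L^{n})^{\frac{1}{n-1}}\Big)^{n}\leq(M^{n-1}L)^{\frac{n}{n-1}}-M^{n}(L^{n})^{\frac{1}{n-1}}. \label{Diskant}
\end{equation}

\begin{prop}
Given $D$ and $A$, there exist $R$ and $\eta>0$ such that if the $R$-thick part of $X$ has volume at least $(1-\eta)\vol(X)$, then $\Gamma$ admits an $A$-steep form. \label{thick}
\end{prop}

\begin{proof}
Choose a rational number $0<\delta<1$ with $(2n+3)\delta A\leq\kappa$. Then choose $\eta$ with $2\eta+(2\eta)^{1/n}<\delta$, and take $R$ from Lemma \ref{Bergman}. Let $\pi:Y\to X^{*}$ be a resolution on which the forms $J_{I}$ define a morphism to a projective space. Denote the pull-back of the hyperplane class by $M$, and set $L:=(2n+3)\pi^{*}\lambda$. Then $L\sim_{\mathbb{Q}}M+E$, where the effective $\mathbb{Q}$-divisor $E$ is the common part of the divisors of the sections $\pi^{*}J_{I}$.

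Integrating the inequality from Lemma \ref{Bergman} over the thick part gives the first of the inequalities
\[(1-2\eta)L^{n}\leq M^{n}\leq M^{n-1}L\leq L^{n},\]
and the others hold since $M$ and $L$ are nef and $E$ is effective. Equation \eqref{Diskant} now yields $s\geq1-2\eta-(2\eta)^{1/n}>1-\delta$. The class $M-(1-\delta)L\sim_{\mathbb{Q}}\delta L-E$ is therefore big. For a sufficiently divisible $m$ there is thus a non-zero modular form $F$, of weight $k=(2n+3)\delta m$, such that the divisor of $\pi^{*}F$ is at least $mE$.

With respect to a continuous metric on $\lambda$ we get $|F|\leq C\max_{I}|J_{I}|^{m}$ on $Y$, hence on $X^{*}$. By Lemma \ref{Jacord}, every ramified arc satisfies $\ord_{c}F\geq\kappa m\geq Ak$. Hence $F$ is $A$-steep.
\end{proof}

The Benjamini--Schramm convergence theorem concerns a sequence of pairwise non-conjugate irreducible lattices in $G$. It states that for every $R$, the proportion of the volume occupied by the $R$-thick part tends to 1 along the sequence. When no factor of $D$ is a ball, the group $G$ has property (T) and this is Theorem 1.5 of \cite{[ABB]}. For congruence lattices it is Theorem A of \cite{[FHR]}, the case of higher rank being due to \cite{[Le]}.

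\begin{thm}
Given $D$ and $A$, all but finitely many conjugacy classes of congruence lattices in $\Aut(D)$ admit an $A$-steep form. If no factor of $D$ is a ball, then this holds without the congruence condition. \label{exist}
\end{thm}

\begin{proof}
By Proposition \ref{thick}, we only have to extend the convergence theorem to pairwise non-conjugate lattices $\Gamma_{i}$ in the possibly disconnected group $\Aut(D)$. A lattice has finite index in its normalizer, so that the theorem applies to the groups $\Gamma_{i}\cap G$. Let $\mu$ be a weak limit of the invariant random subgroups of $\Aut(D)$ defined by the $\Gamma_{i}$. As in Section 3 of \cite{[ABB]}, the required convergence means that $\mu$ is concentrated on the trivial subgroup.

We know that $\mu$-almost every subgroup meets $G$ trivially, and hence has at most one element in each connected component. These elements define a finite measure on $\Aut(D)\setminus G\subseteq\mathrm{End}(\mathfrak{g})$ that is invariant under conjugation by $G$. By Poincar\'{e} recurrence for the unipotent one-parameter subgroups, which generate $G$, this measure is concentrated on the centralizer of $G$. That centralizer is trivial, so the measure vanishes, as required.
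\end{proof}

\section{Tensors along Geodesic Discs \label{Discs}}

We now turn to the source. Certain components of an invariant tensor restrict to functions, rather than to sections of a non-trivial bundle, on a family of geodesic discs. We show that a non-zero component of this kind forces the tensor to have poles, and on a congruence ball quotient to have many of them.

\medskip

Let $\Gamma'\subseteq G'$ be a neat lattice and set $X':=\Gamma'\backslash D'$. The stabilizer $K'$ of 0 contains the circle of rotations $z\mapsto e^{i\theta}z$. Let $H\subseteq G'$ be the subgroup, locally isomorphic to $\mathrm{SU}(1,1)$, that is associated with a totally geodesic linear disc through 0. We identify this disc with $\{|\zeta|<1\}$, and let $a_{\zeta}\in H$ be the transvection taking 0 to $\zeta$.

Let $\mathcal{T}$ be the homogeneous Hermitian holomorphic bundle associated with a representation of $K'$. We fix a vector $\xi$ in the dual of its fiber at 0, and assume that
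\begin{equation}
H\cap K'\mathrm{\ fixes\ }\xi,\mathrm{\ and\ the\ circle\ acts\ on\ }\xi\mathrm{\ by\ a\ character\ }\neq1. \label{xicond}
\end{equation}
Given a $\Gamma'$-invariant meromorphic section $s$ of $\mathcal{T}$, consider the function
\[\phi(g):=\big\langle s(g0),g\xi\big\rangle\quad\mathrm{on}\quad\Gamma'\backslash G',\]
where we equip the latter space with its invariant probability measure. By Equation \eqref{xicond}, the section $\zeta\mapsto a_{\zeta}\xi$ over the disc is $H$-invariant. Since transvections realize parallel transport for the Chern connection, this section is parallel, hence holomorphic. Thus $\phi_{g}(\zeta):=\phi(ga_{\zeta})$ is a meromorphic function on the disc whenever $g0$ is not a pole of $s$. We set
\[\mathcal{E}(g):=\frac{|\phi_{g}'(0)|^{2}}{(1+|\phi_{g}(0)|^{2})^{2}}\qquad\mathrm{and}\qquad\mathcal{N}(g):=\sum_{\zeta}\log\frac{1}{2|\zeta|},\]
where the sum is over the poles of $\phi_{g}$ in $|\zeta|<\frac{1}{2}$, counted with multiplicities.

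\begin{lem}
Assume that $s$ is holomorphic or that $D'$ is a ball. Then $\int\mathcal{E}=C\int\mathcal{N}$ for an absolute constant $C$. \label{FMT}
\end{lem}

\begin{proof}
We first check that $\log^{+}\|s\|$ is integrable on $X'$. If $s$ is holomorphic, then by Koecher's principle it is a section of the canonical extension of $\mathcal{T}$ (see, e.g., \cite{[La]}). Hence $\log^{+}\|s\|$ is bounded by a multiple of $\sum_{j}\log\big|\log|q_{j}|\big|$ in boundary coordinates $q_{j}$, and this is integrable against a volume form of Poincar\'{e} growth.

If $D'$ is the $n$-ball then the toroidal boundary is a smooth divisor, given by $q=0$ in local coordinates $(q,y)$. The volume form is bounded by a multiple of $|q|^{-2}\big|\log|q|\big|^{-n-1}$ times the Lebesgue measure. As $s$ is rational, we have
\[\log^{+}\|s\|\leq C_{1}\big|\log|q|\big|+\big|\log|b(q,y)|\big|\]
for a holomorphic function $b$ that is not divisible by $q$. By the Weierstrass preparation theorem, the integral of the last term over $y$ is bounded for small $q$. Integrability follows because $n\geq2$.

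In both cases the function $\rho:=\frac{1}{2}\log(1+|\phi|^{2})$ is thus integrable on $\Gamma'\backslash G'$. The Ahlfors--Shimizu formula for $\phi_{g}$ reads
\[\frac{1}{\pi}\int_{|\zeta|<1/2}\log\frac{1}{2|\zeta|}\cdot\frac{\mathcal{E}(ga_{\zeta})\,d\mathrm{Leb}(\zeta)}{(1-|\zeta|^{2})^{2}}=\int_{0}^{2\pi}\rho(ga_{e^{i\theta}/2})\frac{d\theta}{2\pi}-\rho(g)+\mathcal{N}(g).\]
When we integrate over $g$, the two terms involving $\rho$ cancel by the invariance of the measure, and what remains is the asserted equality.
\end{proof}

For ball quotients we also use property $(\tau)$, in the following form: the direct sum of the spaces $L^{2}_{0}(\Gamma'\backslash G')$ of functions of mean zero, over all the congruence lattices in $G'=\mathrm{PU}(n,1)$, has no almost invariant vectors. This is due to Selberg, Burger--Sarnak, and Clozel \cite{[C]}. For the uniformity in the algebraic group see Section 4 of \cite{[EMMV]}, and note that the underlying bounds towards the Ramanujan conjecture are independent of the number field. Since $G'$ is simple and $H$ is not amenable, this representation has no almost $H$-invariant vectors either (see Theorem C of \cite{[Sh]}).

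\begin{prop}
Assume that Equation \eqref{xicond} holds.
\begin{enumerate}[$(i)$]
\item If $s$ is holomorphic then $\phi=0$.
\item For every $n\geq2$ there exists $c_{n}>0$ such that if $D'$ is the $n$-ball, $\Gamma'$ is a congruence lattice, and the polar divisor $P$ of $s$ on $X'$ satisfies $\deg P<c_{n}\vol(X')$, then $\phi=0$.
\end{enumerate} \label{vanish}
\end{prop}

\begin{proof}
In part $(i)$ we have $\mathcal{N}=0$, so that $\mathcal{E}=0$ by Lemma \ref{FMT} and $\phi$ is $H$-invariant. Moore's ergodicity theorem implies that $\phi$ is constant, and the action of the circle shows that the constant is 0.

For part $(ii)$, let $b$ be a holomorphic function on the ball whose divisor is the pre-image $\tilde{P}$ of $P$. By Jensen's formula, $\mathcal{N}(g)$ is at most the mean of $\log|b|$ over the $g$-image of the circle $|\zeta|=\frac{1}{2}$, minus $\log|b(g0)|$. Averaging over $gK'$ replaces the circle by a geodesic sphere around $g0$. By the formulae of Green and Poincar\'{e}--Lelong, the resulting difference is $\int_{\tilde{P}}\mathcal{G}(g0,z)\omega^{n-1}(z)$. Here $\mathcal{G}(x,\cdot)\geq0$ is a fixed multiple of the Green function of the corresponding geodesic ball around $x$, extended by 0. This kernel is integrable and depends only on the distance, so that unfolding and Lemma \ref{FMT} give
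\begin{equation}
\int\mathcal{E}\leq C_{n}\frac{\deg P}{\vol(X')}. \label{energy}
\end{equation}

Suppose that $\phi\neq0$. Let $\Phi:\Gamma'\backslash G'\to S^{2}\subseteq\mathbb{R}^{3}$ be the composition of $\phi$ with the inverse stereographic projection. The two horizontal coordinates of $\Phi$ have mean zero, by the action of the circle. Since $\phi$ is finite and non-zero almost everywhere, we can multiply $s$ by a positive constant so that the vertical coordinate has mean zero as well, and this does not change $P$.

Property $(\tau)$ provides a compact set $Q\subseteq H$ and a number $\delta>0$, depending only on $n$, such that the $L^{2}$-distance between $\Phi$ and its translate by some $a\in Q$ is at least $\delta$. On the other hand, $\Phi$ is invariant under $H\cap K'$, and integration along the geodesic from 0 to $a0$ bounds this distance by $C_{Q}(\int\mathcal{E})^{1/2}$. Together with Equation \eqref{energy} this gives $\deg P\geq c_{n}\vol(X')$ for $c_{n}:=\delta^{2}/(C_{n}C_{Q}^{2})$, which establishes part $(ii)$.
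\end{proof}

\section{Maps from Varieties of Higher Rank \label{HighRank}}

Throughout this section $D'$ has rank at least 2. We first show that in the presence of a steep form, the restriction of an equivariant map to every minimal disc is linearly degenerate. We then deduce from this degeneracy that rational maps are modular.

\medskip

Fix an irreducible factor $D'_{1}$ of $D'$, and let $\mathcal{C}$ be the cone of highest weight vectors in its tangent space at 0. This cone spans that tangent space, $K'$ is transitive on its projectivization, and the differentials of the elements of $G'$, which lie in $K'_{\mathbb{C}}$, preserve it. By a \emph{line} we mean an affine line $z+\mathbb{C}v$ with $v\in\mathcal{C}$.

The group $G'$ takes germs of lines to germs of lines. Indeed, translations lie in $G'_{\mathbb{C}}$, so it suffices to consider the stabilizer of 0 in that group. Its Levi factor $K'_{\mathbb{C}}$ acts linearly. Its unipotent radical is generated by vector fields of the form $z\mapsto[z,[z,w]]$, which are tangent to $\mathbb{C}v$ because $v$ is a long root vector.

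For a neat lattice $\Gamma'\subseteq G'$ and a Zariski open subset $U\subseteq X'$, we denote by $p:\tilde{U}\to D'$ the natural local isomorphism. We use it to transfer coordinates and germs of lines to $\tilde{U}$.

\begin{prop}
Let $F$ be an $A$-steep form for $\Gamma$, with $A\geq\dim V$. Let $\varphi:\tilde{U}\to D$ be a non-constant holomorphic map, equivariant with respect to a homomorphism $\pi_{1}(U)\to\Gamma$, such that $F\circ\varphi\not\equiv0$. Let $\mathbb{P}(V_{0})\subseteq\mathbb{P}(V)$ be the linear span of its image. Then $\varphi$ maps every germ of a line into a hyperplane of $\mathbb{P}(V_{0})$. \label{Wronsk}
\end{prop}

\begin{proof}
Set $r:=\dim V_{0}\geq2$ and $m:=\binom{r}{2}$. The monodromy group preserves $V_{0}$. By Deligne's theorem the identity component of its Zariski closure is semi-simple (see \cite{[A]}), so that its determinant on $V_{0}$ has finite order. Replacing $F$ by a power, we may assume that this order divides the weight $k$.

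Lift $\varphi$ locally to a nowhere vanishing $V_{0}$-valued function $\sigma$, write $F\circ\varphi=h\sigma^{k}$, and for $v\in\mathcal{C}$ define
\[W(z,v):=\det\nolimits_{V_{0}}\big(\sigma,\partial_{v}\sigma,\ldots,\partial_{v}^{r-1}\sigma\big)\qquad\mathrm{and}\qquad s:=W^{k}h^{r}.\]
Multiplying $\sigma$ by a function $\chi$ multiplies $W$ by $\chi^{r}$ and $h$ by $\chi^{-k}$, so that $s$ is independent of the lift. It is unaffected by the monodromy of $\varphi$, by our assumption on $k$. Moreover, $W$ is the Wronskian of the restriction of $\sigma$ to a line, and under a change of parameter it is multiplied by the $m$th power of the derivative. Since $\Gamma'$ permutes the lines, $s$ descends to a holomorphic section over $U$ of the homogeneous bundle $\mathcal{T}$ whose fiber consists of the homogeneous polynomial functions of degree $km$ on $\mathcal{C}$.

This section is holomorphic at a general point of every unramified divisor. At a general point of a ramified divisor we use the lift $\sigma$ from Lemma \ref{local}. As $\exp(\tau N)$ has determinant 1 on $V_{0}$, Equation \eqref{deriv} gives $W=O(|t|^{-m})$, while steepness gives $h=O(|t|^{Ak})$. Since $rA\geq m$, the section $s$ is bounded there. By the theorems of Riemann and Hartogs, it is holomorphic on all of $X'$.

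Because the rank is at least 2, the polydisc theorem provides a totally geodesic bidisc through 0 whose first factor is tangent to a vector $v_{0}\in\mathcal{C}$. Let $H$ be the group associated with the second factor, which acts trivially on the first one. Evaluation at $v_{0}$ is then a vector $\xi$ satisfying Equation \eqref{xicond}, since $km>0$. Part $(i)$ of Proposition \ref{vanish} and the transitivity of $K'$ show that $s=0$. Thus $W=0$, and holomorphic functions of one variable whose Wronskian vanishes are linearly dependent. This gives the required hyperplane.
\end{proof}

We now recall three facts about a connected Shimura variety $S$ of neat level, with uniformization $q:\Omega\to S$.
\begin{enumerate}[$(a)$]
\item Consider a morphism from a smooth connected variety to $S$, and let $\mathbf{M}$ be the identity component of the Zariski closure over $\mathbb{Q}$ of its monodromy group. Then $\mathbf{M}$ is semi-simple, and the lifted image lies in a single orbit of $\mathbf{M}(\mathbb{R})^{0}$. This orbit is a totally geodesic Hermitian symmetric subdomain, and it covers the smallest weakly special subvariety containing the image (see \cite{[A]} and Sections 3 and 4 of \cite{[Mo]}).
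\item There are only countably many special subvarieties. If $S=\prod_{j}S_{j}$ with $\mathbb{Q}$-simple groups, and a point of $S$ lies on no proper special subvariety, then every proper weakly special subvariety through that point is contained in a fiber of one of the projections $S\to S_{j}$ (see Section 4 of \cite{[Mo]}).
\item If $T\subseteq\check{\Omega}$ and $Y\subseteq S$ are algebraic subsets with $\dim T+\dim Y\leq\dim S$, then $q$ maps every irreducible germ of a curve in $T\cap q^{-1}(Y)$ into a proper weakly special subvariety. This is Theorem 1.1 of \cite{[MPT]}, applied to $T\times Y$.
\end{enumerate}

\begin{thm}
Let $F$ be an $A$-steep form for $\Gamma$, with $A\geq\dim V$. Let $\Gamma'$ be any lattice acting on a domain $D'$ of rank at least 2. Then every rational map $f:X'\dashrightarrow X$ with $F\circ f\not\equiv0$ is modular. \label{super}
\end{thm}

\begin{proof}
We may shrink $\Gamma'$, so we assume that it is neat and contained in $G'$. Let $\tilde{f}:\tilde{U}\to D$ be the lift of $f$. Apply fact $(a)$ to the map $(p,\tilde{f})$, over a finite \'{e}tale cover of $U$ on which the monodromy is neat. This gives a group $\mathbf{M}\subseteq\mathbf{G}'\times\mathbf{G}$ and an orbit $\Omega\subseteq D'\times D$, and the $\mathbb{Q}$-simple factors of $\mathbf{M}$ decompose $\Omega$ as $\Omega_{0}\times\ldots\times\Omega_{l}$. Each $\Omega_{j}$ has positive dimension, since the monodromy is discrete and Zariski dense in each factor.

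The group $\pi_{1}(U)$ maps onto $\Gamma'$, so that $\mathbf{M}$ maps onto $\mathbf{G}'$ by the Borel density theorem. Hence one factor, say the one with index 0, is isogenous to $\mathbf{G}'$ under this map, and the others lie in the kernel. We can thus identify $\Omega_{0}$ with $D'$. Setting $\Omega_{+}:=\prod_{j\geq1}\Omega_{j}$, and denoting by $\iota:D'\times\Omega_{+}\to D$ the projection from $\Omega$ to $D$, we have
\[\tilde{f}=\iota(p,\theta)\qquad\mathrm{for\ a\ holomorphic\ map}\qquad\theta=(\theta_{1},\ldots,\theta_{l}):\tilde{U}\to\Omega_{+}.\]
The map $\iota$ is totally geodesic, and it is injective in the second variable. If $l=0$ then $f$ is modular. We therefore assume that $l\geq1$ and derive a contradiction. Note that no $\theta_{j}$ is constant, because an infinite discrete group has no fixed point.

We begin by freezing the first variable of $\iota$. Let $\Lambda$ be the stabilizer of $\Omega$ in $\Gamma'\times\Gamma$. It contains the monodromy group of $U$, since the latter normalizes the identity component of its Zariski closure and preserves the image of $\tilde{U}$. It also contains an arithmetic subgroup of the factor with index 0. After shrinking $\Gamma'$ again, which does not change $\Omega$, we may thus assume that for every $\gamma\in\Gamma'$ some element of $\Lambda$ acts on $\Omega$ as $(z,y)\mapsto(\gamma z,y)$.

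An element $\alpha\in\pi_{1}(U)$ acts on $\Omega$ as $(z,y)\mapsto(\gamma z,\beta y)$, with $\gamma\in\Gamma'$ and $\beta\in\Aut(\Omega_{+})$. The map $(z,y)\mapsto(z,\beta y)$ is then induced by an element $(1,g)\in\Lambda$, which means that $\iota(z,\beta y)=g\iota(z,y)$. Choose $x_{0}\in\tilde{U}$ with $F(\tilde{f}(x_{0}))\neq0$, set $z_{0}:=p(x_{0})$, and define
\[\varphi:=\iota(z_{0},\theta):\tilde{U}\to D.\]
Then $\varphi\circ\alpha=g\varphi$. The element $g\in\Gamma$ is determined by $\alpha$, because $\varphi(x_{0})=\tilde{f}(x_{0})$ has a trivial stabilizer. Hence $\varphi$ satisfies the hypotheses of Proposition \ref{Wronsk}. As $\iota(z_{0},\cdot)$ extends to an algebraic map of the compact duals, we conclude that $\theta$ maps every germ of a line into a proper algebraic subset of $\check{\Omega}_{+}$.

Next, choose neat congruence quotients $S_{j}$ of the domains $\Omega_{j}$, and set $S:=\prod_{j=0}^{l}S_{j}$. The map $(p,\theta)$ descends to a map from a finite \'{e}tale cover $U_{1}$ of $U$ to $S$, which is algebraic by \cite{[Bo]}. The closure $Y$ of its image has dimension $\dim D'$, and by fact $(a)$ it lies in no proper special subvariety of $S$.

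We claim that for $j\geq1$ the derivative $\partial_{v}\theta_{j}(x)$ does not vanish identically on $\tilde{U}\times\mathcal{C}$. Otherwise $\theta_{j}$ is locally constant along the factor $D'_{1}$, and pulling back a suitable function from $S_{j}$ gives a non-constant rational function on $U_{1}$ with the same property. The coefficients of its characteristic polynomial over $\mathbb{C}(X')$ are then constant along $D'_{1}$, and so they are constant by Moore's theorem. This is impossible, which proves the claim.

Avoiding countably many proper analytic subsets, we can now choose a pair $(x,v)\in\tilde{U}\times\mathcal{C}$ such that $\partial_{v}\theta_{j}(x)\neq0$ for every $j\geq1$, and such that the image of $x$ lies on no proper special subvariety of $S$. Consider the image under $(p,\theta)$ of the germ of the line through $x$ in the direction $v$. It lies in $T\cap q^{-1}(Y)$, where $T$ is the product of an algebraic curve in $\check{D}'$ with a proper algebraic subset of $\check{\Omega}_{+}$. Thus
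\[\dim T+\dim Y\leq\dim\Omega_{+}+\dim D'=\dim S.\]
By facts $(c)$ and $(b)$, the projection of this germ to one of the factors $S_{j}$ is constant. This is false for $j=0$ because $p$ is a local isomorphism, and for $j\geq1$ by the choice of $v$. Hence $l=0$, and $f$ is modular.
\end{proof}

A totally geodesic holomorphic map $\iota:D'\to D$ is constant along some of the irreducible factors, and embeds the product of the others. If it induces a non-constant rational map $f$ then no factor is collapsed, by Moore's theorem. In particular, if $f$ is dominant then $\iota$ is an isomorphism. In this case $\iota\Gamma'\iota^{-1}$ preserves every $\Gamma$-orbit, and is therefore a subgroup of $\Gamma$, of index $\deg f$. Taking $Z$ to be the divisor of a steep form, Theorems \ref{exist} and \ref{super} thus give the following result.

\begin{cor}
For all but finitely many conjugacy classes of congruence lattices $\Gamma\subseteq\Aut(D)$ there is a hypersurface $Z\subseteq X$ such that, for every lattice $\Gamma'$ acting on a domain $D'$ of rank at least 2, every rational map $X'\dashrightarrow X$ with image not contained in $Z$ is modular. Every dominant rational map $X'\dashrightarrow X$ is then induced by an isomorphism $D'\cong D$ carrying $\Gamma'$ into $\Gamma$. If no factor of $D$ is a ball, then this holds without the congruence condition. \label{dominant}
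\end{cor}

\section{Ball Quotients and Birational Maps \label{Balls}}

A ball contains no totally geodesic bidisc, so that the proof of Proposition \ref{Wronsk} does not apply to it. However, the Schwarzian derivative has a component that satisfies Equation \eqref{xicond}. Its poles cannot be removed by a modular form, but a comparison of volumes shows that there are few of them.

\medskip

Let $D=D'\subseteq\mathbb{P}^{n}$ be the $n$-ball. In this section $\sigma$ denotes a lift of a map into $D$ to $\mathbb{C}^{n+1}\setminus\{0\}$, rather than to $V$. Since $K_{\mathbb{P}^{n}}=\mathcal{O}(-n-1)$, Lemma \ref{local} and Equation \eqref{deriv} hold for such lifts, with $h\sigma^{(n+1)k}$ in place of $h\sigma^{k}$.

Given a local biholomorphism between open subsets of $D$, with lift $\sigma$, we write
\begin{equation}
W:=\det(\sigma,\partial_{1}\sigma,\ldots,\partial_{n}\sigma)\qquad\mathrm{and}\qquad\partial_{j}\partial_{l}\sigma=\sum_{i=1}^{n}b^{i}_{jl}\partial_{i}\sigma+b_{jl}\sigma. \label{Schwarz}
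\end{equation}
The \emph{Schwarzian derivative} is the trace-free part of $(b^{i}_{jl})$, viewed as a symmetric bilinear map from the tangent bundle to itself. It is independent of the lift, it is unchanged by projective transformations of the target, and it transforms as a tensor under projective transformations of the source. For $n\geq2$ it vanishes only if the map is projective (see \cite{[Y]}).

\begin{prop}
Let $\Gamma$ and $\Gamma'$ be lattices acting on the $n$-ball, with $\Gamma'$ a congruence lattice. Assume that $\Gamma$ admits an $A$-steep form, where $A>(n+1)\max\{1,c_{n}^{-1}\}$. Then every dominant rational map $f:X'\dashrightarrow X$ with $\deg f\cdot\vol(X)\geq\vol(X')$ is modular. \label{ball}
\end{prop}

\begin{proof}
The hypotheses are preserved when $\Gamma'$ is replaced by a congruence subgroup, so we assume that it is neat. Let $F$ be the steep form, of weight $k$. The Schwarzian derivative of $\tilde{f}$ descends to a tensor $s$ on a Zariski open subset of $X'$.

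For a prime divisor $E=\{t=0\}$ of $X'$, set $\varepsilon_{E}:=1$ if $E$ is ramified and $\varepsilon_{E}:=0$ otherwise. Take $\sigma$ and $h$ from Lemma \ref{local} at a general point of $E$, and let $r_{E}$ and $m_{E}$ be the orders in $t$ of $W$ and of $h$. By Cramer's rule, $Wb^{i}_{jl}$ is a determinant involving a total of $n+1$ differentiations of $\sigma$. Equation \eqref{deriv} shows that its order is at least $-(n+1)\varepsilon_{E}$, and that $r_{E}\geq-n\varepsilon_{E}$. Thus $s$ is meromorphic outside a set of codimension 2, hence on all of $X'$, and its polar divisor satisfies
\begin{equation}
P\leq\sum_{E}\big(r_{E}+(n+1)\varepsilon_{E}\big)E. \label{polar}
\end{equation}

Let $p_{1}$ and $p_{2}$ be the projections from a resolution of the graph of $f$ in $X'^{*}\times X^{*}$, and set $\ell:=p_{2}^{*}\lambda\cdot(p_{1}^{*}\lambda')^{n-1}$. The Khovanskii--Teissier inequality gives $\ell^{n}\geq\deg f\cdot\vol(X)\vol(X')^{n-1}$, so that $\ell\geq\vol(X')$. By Lemma \ref{local}, $m_{E}$ is the multiplicity of the strict transform of $E$ in the divisor of the section $p_{2}^{*}F$ of $p_{2}^{*}\lambda^{k}$. The remaining components of this divisor have images of codimension at least 2 in $X'^{*}$. Since $m_{E}\geq Ak\varepsilon_{E}$, we get
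\[\sum_{E}m_{E}\deg E=k\ell\qquad\mathrm{and}\qquad\sum_{E}\varepsilon_{E}\deg E\leq\frac{\ell}{A}.\]

On the other hand, the pull-back of $F$ as a pluricanonical form is a constant multiple of $hW^{k}(dz_{1}\wedge\ldots\wedge dz_{n})^{k}$. This is a rational section of $\lambda'^{k}$, and therefore $\sum_{E}(m_{E}+kr_{E})\deg E=k\vol(X')$. Substituting these relations into Equation \eqref{polar} yields
\[\deg P\leq\vol(X')-\Big(1-\frac{n+1}{A}\Big)\ell\leq\frac{n+1}{A}\vol(X')<c_{n}\vol(X').\]

Now let $H$ be the group associated with the first coordinate disc, and let $\xi$ be the functional $s\mapsto dz_{1}\big(s(\partial_{2},\partial_{2})\big)$. An element of $H\cap K'$ multiplies $z_{1}$ by $e^{2i\theta}$ and the other coordinates by $e^{i\theta}$, so that it fixes $\xi$. The circle acts on $\xi$ by a non-trivial character. Part $(ii)$ of Proposition \ref{vanish} therefore applies, and shows that $s(v,v)$ is orthogonal to $v^{\perp}$ for every tangent vector $v$. This means that $s(v,v)$ is always a multiple of $v$, and a trace-free tensor with this property vanishes.

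It follows that $\tilde{f}=g\circ p$ for some $g\in\mathrm{PGL}_{n+1}(\mathbb{C})$, and equivariance gives $g\Gamma'g^{-1}\subseteq\Gamma$. By the Borel density theorem $g$ normalizes $\mathrm{PU}(n,1)$, which is its own normalizer for $n\geq2$. Hence $g$ is an automorphism of the ball, and $f$ is modular.
\end{proof}

\begin{thm}
For every $n\geq2$, only finitely many isomorphism classes of pairs $(D,\Gamma)$, with $\dim D=n$ and $\Gamma$ a congruence lattice, admit a non-modular birational map from $\Gamma\backslash D$ to the variety associated with some such pair. For all the other pairs, the group of birational automorphisms of $\Gamma\backslash D$ is $N_{\Aut(D)}(\Gamma)/\Gamma$. \label{birat}
\end{thm}

\begin{proof}
There are finitely many domains of dimension $n$, so that one value of $A$ suffices for Theorem \ref{super} and Proposition \ref{ball} for all of them. By Theorem \ref{exist} there is a number $v$ such that every pair of volume greater than $v$ admits an $A$-steep form. We call these pairs \emph{large}. The remaining pairs are finite in number, by \cite{[BP]}.

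Let $f:X'\dashrightarrow X$ be a birational map such that at least one of the two varieties is large. After inverting $f$ if necessary, we may assume that $\vol(X)\geq\vol(X')$, and then $X$ is large. If $D'$ has rank at least 2 then $f$ is modular by Theorem \ref{super}. If both domains are balls then $f$ is modular by Proposition \ref{ball}.

In the remaining case $D'$ is a ball and $D$ is not. Then $X'$ cannot be large, for otherwise Theorem \ref{super}, applied to $f^{-1}$, would give $D\cong D'$. So there are finitely many possibilities for $X'$. By the previous paragraph, each of them is birational to at most one large pair of rank at least 2. This gives the asserted finiteness, and the statement about automorphisms follows from the description of dominant modular maps preceding Corollary \ref{dominant}.
\end{proof}

\section{Moduli Spaces of K3 Surfaces \label{K3Sec}}

Our results reduce questions about rational maps to questions about inclusions of arithmetic groups. We conclude by carrying out this reduction for the moduli spaces of K3 surfaces, whose groups contain reflections in every degree.

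\medskip

Let $L_{d}$ be the orthogonal sum of $\langle-2d\rangle$, two hyperbolic planes, and two copies of $E_{8}(-1)$. This is an even lattice of signature $(2,19)$, and its discriminant group $L_{d}^{*}/L_{d}$ is cyclic of order $2d$. The associated domain $D$ is irreducible of rank 2, with $\Aut(D)=\mathrm{O}^{+}(L_{d}\otimes\mathbb{R})/\{\pm1\}$. Let $\widetilde{\mathrm{O}}^{+}(L_{d})$ be the subgroup of $\mathrm{O}^{+}(L_{d})$ that acts trivially on the discriminant group, and let $\Gamma_{d}$ be its image in $\Aut(D)$. Then $\mathcal{F}_{2d}=\Gamma_{d}\backslash D$ (see, e.g., \cite{[GHS]}).

\begin{lem}
Let $M\subseteq L_{d}\otimes\mathbb{R}$ be an integral lattice of full rank, with a cyclic discriminant group, that is preserved by $\widetilde{\mathrm{O}}^{+}(L_{d})$. Then $L_{d}\subseteq M$. \label{invlat}
\end{lem}

\begin{proof}
Write $L_{d}$ as the orthogonal sum of a hyperbolic plane, with standard basis $w$ and $w'$, and a lattice $L_{0}$. For $x\in L_{0}$, the vector $r_{x}:=w-\big(1+\frac{x^{2}}{2}\big)w'+x$ has square $-2$. These vectors generate $L_{d}$, because $r_{x+y}-r_{x}-r_{y}+r_{0}=-(x,y)w'$ and we can take $(x,y)=1$. The Eichler transvections along $w'$ permute them transitively.

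These transvections and the reflections $z\mapsto z+(z,r_{x})r_{x}$ all lie in $\widetilde{\mathrm{O}}^{+}(L_{d})$. Hence $M\cap\mathbb{R}r_{x}=\mathbb{Z}ar_{x}$ for some $a>0$ that is independent of $x$, and $(M,r_{x})\subseteq a\mathbb{Z}$. It follows that $aL_{d}\subseteq M\subseteq aL_{d}^{*}$, so that $\mathbb{Z}aw\oplus\mathbb{Z}aw'$ is an orthogonal summand of $M$. Thus $a^{2}$ is an integer, and the discriminant group of $M$ contains $(\mathbb{Z}/a^{2}\mathbb{Z})^{2}$. Since that group is cyclic we get $a=1$, and the lemma follows.
\end{proof}

\begin{thm}
The following statements hold for all sufficiently large $d$.
\begin{enumerate}[$(i)$]
\item For any $d'\geq1$, a dominant rational map $\mathcal{F}_{2d'}\dashrightarrow\mathcal{F}_{2d}$ exists if and only if $d'=m^{2}d$ for an integer $m$. The two spaces are birational only if $d'=d$.
\item The group of birational automorphisms of $\mathcal{F}_{2d}$ is $(\mathbb{Z}/2\mathbb{Z})^{\nu(d)-1}$, where $\nu(d)$ is the number of primes dividing $d$.
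\end{enumerate} \label{K3}
\end{thm}

\begin{proof}
An isomorphism of the domains is induced by an isometry of the real quadratic spaces. If it carries $\Gamma_{d'}$ into $\Gamma_{d}$, then by Lemma \ref{invlat} this isometry carries $L_{d'}$ into $L_{d}$, and $d'/d$ is the square of the index. In particular the groups $\Gamma_{d}$ are pairwise non-conjugate, so that Corollary \ref{dominant} applies for large $d$. Conversely, the natural inclusion $L_{m^{2}d}\subseteq L_{d}$ gives an inclusion $\Gamma_{m^{2}d}\subseteq\Gamma_{d}$. This yields part $(i)$.

Taking $d'=d$ shows that the normalizer of $\Gamma_{d}$ is $\mathrm{O}^{+}(L_{d})/\{\pm1\}$. By \cite{[Ni]}, the group $\mathrm{O}^{+}(L_{d})$ maps onto the orthogonal group of $L_{d}^{*}/L_{d}$. The latter consists of the residues $x$ modulo $2d$ with $x^{2}\equiv1$ modulo $4d$, and is isomorphic to $(\mathbb{Z}/2\mathbb{Z})^{\nu(d)}$. Dividing by $\{\pm1\}$ gives part $(ii)$.
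\end{proof}

\end{document}
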